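\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\map}{\longrightarrow}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Fbar}{\overline{\FF}_p}
\newcommand{\AAA}{{\mathcal A}}
\newcommand{\HHH}{{\mathcal H}}
\newcommand{\OOO}{{\mathcal O}}
\newcommand{\PPP}{{\mathcal P}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Fl}{{\mathrm{Fl}}}
\newcommand{\der}{{\mathrm{der}}}
\newcommand{\dR}{{\mathrm{dR}}}
\newcommand{\cris}{{\mathrm{cris}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
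\DeclareMathOperator{\tr}{tr}

\title{Isolated Points of Hodge Loci with Typical Periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\parskip=1pt
\setcounter{tocdepth}{1}
\tableofcontents
\parskip=5pt

\section{Introduction}

Take an irreducible curve $C$, defined over a number field, in the plane whose coordinates are the $j$-invariants of two elliptic curves. Suppose that $C$ is not horizontal, vertical or modular. The points at which the two elliptic curves are isogenous are dense in $C$. One expects that at most of these points nothing further happens, that is, that the curves have no complex multiplication. This follows from a theorem of Andr\'e \cite{Andre:CM}: there are only finitely many CM points on $C$.

There is also a $p$-adic way to find isogenous pairs. Suppose that $C$ crosses the diagonal transversally at a point $x$, and let $p$ be a large prime of ordinary reduction for $x$. In the Serre--Tate parameters $q_1,q_2$ near $x$, the diagonal is given by $q_1=q_2$. If $\zeta$ is a primitive $p$-th root of unity, the equation
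\[
   q_1=\zeta q_2
\]
has a solution $y$ on $C$, at distance $|p|^{1/(p-1)}$ from $x$. The two elliptic curves at $y$ are again isogenous.

Now take the family of smooth quintic surfaces. It has $40$ moduli, and each new divisor class imposes $4$ conditions. So there are isolated surfaces carrying ten new classes, and these are known to be dense. Do they have Picard number exactly $11$? When a Hodge locus has positive dimension, a question of this kind is settled by passing to a very general point. When it consists of isolated points there is no room to move, and the points to be avoided need not be CM points. The Zilber--Pink conjecture predicts that they are not Zariski dense, but that conjecture is open. Khelifa and Urbanik \cite{KU} single out this difficulty as the one missing ingredient in their answer to a question of Baldi, Klingler and Ullmo \cite[Question 2.9]{BKU}: when does a variation of Hodge structure have a typical Hodge locus?

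In this paper we construct the required isolated points unconditionally, in two settings: divisor classes on families of projective varieties, with no restriction on $h^{2,0}$, and arbitrary Hodge classes on families of abelian varieties. We start from an intersection point $x$ which may be very degenerate, and pass to a $p$-adic neighbour $y$ as above. Ordinary reduction is not needed, since the $p$-curvature of the Gauss--Manin connection takes the place of the Serre--Tate parameters. The point $y$ is so ramified that modulo $p$ it looks like a long jet of a curve. An unwanted class at $y$ would then contradict functional transcendence.

The conjectures of \cite{BKU} and \cite{KU} ask for more than we prove, in two respects. We obtain Zariski density, not density in the classical topology. And outside the case of abelian varieties we control the Picard number, not the whole Mumford--Tate group. We return to both points in the last section.

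\section{Statement of results}
\label{section:results}

We begin with notation, earlier work, and the published results on which the proofs rest. The new results are in (\ref{subsec:new}).

\subsection{Notation}
\label{subsec:notation}

Let $X\to V$ be a smooth projective family with connected fibres over a smooth irreducible quasi-projective variety, all defined over $\Qbar\subset\CC$. We study its cohomology in degree $w$, where $w$ is $1$ or $2$. Write $\HHH$ for the de Rham bundle, $\nabla$ for the Gauss--Manin connection and $F$ for the Hodge filtration. Let $G$ be the generic Mumford--Tate group of $H^1$ or of $H^2(1)$, and let $D$ be its connected Mumford--Tate domain. The compact dual $\check D$ is a subvariety of a flag variety $\Fl$. On a small ball $B\subset V(\CC)$ there is a period map
\[
   \PPP:B\map D\subset\check D\subset \Fl .
\]
Its generic rank is the \emph{period dimension} of the family. A point is \emph{Hodge generic} if its Mumford--Tate group is $G$. The \emph{monodromy group} will mean the identity component of the Zariski closure of the image of $\pi_1(V)$.

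A \emph{subdatum} $(M,D_M)$ consists of the Mumford--Tate group $M$ of a point of $D$, together with the $M(\RR)^+$-orbit $D_M$ of that point. Its compact dual is $\check D_M\subset\check D$. Throughout we put
\[
   m=\dim D_M,\qquad d=\dim D-\dim D_M .
\]

\subsection{Typical intersections}
\label{subsec:typical}

A component of a Hodge locus with generic datum $(M,D_M)$ is \emph{typical} if its image has the expected codimension $d$ in the image of the period map. For this the period dimension must be at least $d$. Conversely, suppose that the monodromy group is $G^{\der}$ and is $\QQ$-simple. Khelifa and Urbanik prove the following \cite[Theorem 1.9]{KU}.

\begin{itemize}
\renewcommand{\labelitemi}{$\circ$}
\parskip5pt
\item If the period dimension is at least $d$, then the points whose Mumford--Tate group is \emph{contained} in a rational conjugate of $M$ are dense in $V(\CC)$.
\item If the period dimension is \emph{greater} than $d$, then the typical components of this locus are dense.
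\end{itemize}

The first statement is also due to Eterovi\'c and Scanlon \cite{ES}. Among its predecessors are Green's criterion \cite{CHM} and the work of Chai \cite{Chai}, Oguiso \cite{Oguiso}, and Tayou and Tholozan \cite{TT}. When the period dimension equals $d$, the second statement is left as a conjecture in \cite{KU}. If the only possible degenerate points are CM points, one can appeal to the Andr\'e--Oort theorem, as is done in \cite{BKU} for Jacobians of Mumford's type in genus four.

\subsection{Functional transcendence}
\label{subsec:AS}

An irreducible subvariety of $V$ is \emph{weakly special} if it is maximal among those with the same monodromy group; see \cite{KO}. We use the following case of the Ax--Schanuel theorem of Bakker and Tsimerman \cite[Theorem 1.1]{BT}. Suppose that the monodromy group is $G^{\der}$ and that $\PPP$ is an immersion. Let $Z\subset\Fl$ be an algebraic subvariety with $\dim Z+\dim V\le\dim D$. Then every component of $\PPP^{-1}(Z)$ of positive dimension lies in a proper weakly special subvariety of $V$.

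We also use Andr\'e's theorem \cite{Andre:MT} that the monodromy group of a subvariety is normal in the derived group of its generic Mumford--Tate group.

\subsection{The $p$-curvature}
\label{subsec:katz}

Consider a smooth projective family over a smooth base of characteristic $p$, with locally free Hodge cohomology and degenerate Hodge--de Rham spectral sequence. Let $t_i$ be \'etale coordinates on the base, and let $\nabla_i=\nabla_{\partial/\partial t_i}$. The operators $\Psi_i=\nabla_i^p$ are linear over the structure sheaf, and they commute. The bundle $\HHH$ has a conjugate filtration
\[
   0=C_{-1}\subset C_0\subset\dots\subset C_w=\HHH,
\]
and the Cartier operator identifies $C_a/C_{a-1}$ with the Frobenius pullback of $F^a/F^{a+1}$. Katz \cite[Theorem 3.2]{Katz} proves that $\Psi_i(C_a)\subset C_{a-1}$, and that the induced map on graded pieces is, up to a sign depending only on $a$ and $w$, the Frobenius pullback of the Kodaira--Spencer map $\kappa(\partial/\partial t_i)$. In particular, any product of $w+1$ of the $\Psi_i$ vanishes.

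\subsection{Crystalline classes}
\label{subsec:crystalline}

Let $W=W(\Fbar)$, with fraction field $L_0$, and let $R$ be the ring of integers of a finite extension $L$ of $L_0$. For a smooth projective $R$-scheme $X$ with special fibre $X_0$ there is a canonical isomorphism \cite{BO}
\[
   H^w_{\dR}(X_L)\cong H^w_{\cris}(X_0/W)\otimes_W L .
\]
We call a de Rham tensor \emph{unramified} if it is defined over $L_0$ on the right-hand side. We need three facts.

\begin{itemize}
\parskip5pt
\item[(C1)] The Chern class of a line bundle on $X$ corresponds to that of its restriction to $X_0$, and so is unramified. If a line bundle on $X_0$ has its Chern class in $F^1H^2_{\dR}(X_L)$, then its $p^a$-th power extends to $X$ for some $a$. See \cite[\S3, Theorem 3.8]{BO}.

\item[(C2)] The de Rham component of a Hodge tensor of weight zero on an abelian variety over $\Qbar$ is defined over $\Qbar$ \cite{Deligne}. The $p$-adic comparison isomorphism carries it to the \'etale component \cite{Blasius}. At a place of good reduction it is therefore unramified and fixed by the crystalline Frobenius.

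\item[(C3)] Let $A$ be an abelian variety over a sufficiently large number field. At each place of good reduction, the conjugacy class of Frobenius in the Mumford--Tate group of $A$ is defined over $\QQ$. It is the same for $\ell$-adic cohomology, $\ell\ne p$, as for crystalline cohomology. This is contained in the main theorem of Kisin and Zhou \cite{KZ}.
\end{itemize}

\subsection{New results}
\label{subsec:new}

First let $w=2$. A relatively ample class gives a quadratic form on $H^2(X_v,\QQ)$. Let $\Lambda_0$ be the rational N\'eron--Severi group of a very general fibre, and let $\rho$ be its rank.

\begin{theorem}
\label{theorem:picard}
Suppose that the monodromy group of $X\to V$ on $H^2$ is $SO(\Lambda_0^\perp)$, and that $\dim\Lambda_0^\perp\ge5$. Let $r$ be a positive integer such that $r\,h^{2,0}$ is at most the period dimension. Then the points $y\in V(\Qbar)$ at which $X_y$ has Picard number exactly $\rho+r$ are Zariski dense in $V$.
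\end{theorem}

By (\ref{subsec:typical}), the essential case is that in which $r\,h^{2,0}$ equals the period dimension. Here are two instances.

\begin{corollary}
\label{cor:quintic}
The smooth quintic surfaces over $\Qbar$ of Picard number exactly $11$ are Zariski dense in the space of all quintic surfaces.
\end{corollary}

\begin{corollary}
\label{cor:K3}
Consider a non-isotrivial family of K3 surfaces over a curve defined over $\Qbar$. Suppose that the very general fibre has Picard number $\rho\le17$, and that its transcendental Hodge structure has endomorphism algebra $\QQ$. Then infinitely many fibres have Picard number exactly $\rho+1$.
\end{corollary}

For abelian varieties we can prescribe all Hodge classes. Let $T=\Gamma\backslash D$ be a connected Shimura variety of Hodge type, with generic Mumford--Tate group $G$ and with $\Gamma$ small enough that $T$ is smooth and carries a family of abelian varieties $A_y$.

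\begin{theorem}
\label{theorem:abelian}
Suppose that $G^{\der}$ is $\QQ$-simple. Let $V\subset T$ be an irreducible subvariety over $\Qbar$ which contains a Hodge generic point of $T$. Let $(M,D_M)$ be a subdatum with $0<d\le\dim V$. Then there is a Zariski dense set of points $y\in V(\Qbar)$ with the following property: for some $\gamma\in G(\QQ)$, the variety $V$ meets the image of $\gamma D_M$ transversally at $y$, and the Mumford--Tate group of $A_y$ is exactly $\gamma M\gamma^{-1}$.
\end{theorem}

This answers the question of Baldi, Klingler and Ullmo for these variations.

\begin{corollary}
\label{cor:criterion}
Such a $V$ has a nonempty typical Hodge locus if and only if $T$ contains a proper special subvariety of codimension at most $\dim V$. In particular, for $g\ge2$, a Hodge generic subvariety of $\AAA_g$ of dimension $g-1$, defined over $\Qbar$, has a Zariski dense set of typical points.
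\end{corollary}

\begin{corollary}
\label{cor:RM}
Every totally real field of degree six is the endomorphism algebra of the Jacobian of a smooth curve of genus six. Every totally real field of degree five is the endomorphism algebra of the intermediate Jacobian of a smooth cubic threefold. For each field, these curves or threefolds are Zariski dense in moduli.
\end{corollary}

\noindent
{\bf Remark.} The very recent preprint \cite{Likelihood} also studies the algebraic points at which a subvariety of $\AAA_g$ meets a Hecke translate of a special subvariety with no drop in the Mumford--Tate group. We have not made a detailed comparison with its results, and we claim no priority for Theorem \ref{theorem:abelian} and its corollaries where the two overlap. The period domain in Theorem \ref{theorem:picard} is in general not Hermitian symmetric, and the proof of that theorem uses no abelian varieties.

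Several of our tools have been used in related ways. Maulik and Poonen \cite{MP} use (C1) to study the jumping of Picard numbers. Lawrence and Venkatesh \cite{LV} apply the Ax--Schanuel theorem to $p$-adic period maps, and Urbanik \cite{Urbanik} uses jets to carry it to large characteristic. Proposition \ref{prop:primes} below is the trace argument of \cite{Ogus} and \cite{BZ}.

\section{Points at distance $|p|^{1/(p-1)}$}
\label{section:construction}

In this section we assume that the monodromy group is $G^{\der}$ and is $\QQ$-simple. We fix a subdatum $(M,D_M)$ with $d$ positive and at most the period dimension. We also fix a proper closed subset $Y\subset V$, defined over $\Qbar$, which is to be avoided.

We may assume that
\begin{equation}
\label{eq:reduction}
   \dim V=d\quad\text{and}\quad \PPP \text{ is an immersion.}
\end{equation}
Indeed, a general complete intersection of dimension $d$ in $V$ is smooth and irreducible, is not contained in $Y$, and has period dimension $d$. Its fundamental group maps onto that of $V$, by the Lefschetz theorem for quasi-projective varieties \cite[Part II]{GM}. We choose it over $\Qbar$ and pass to a dense open subset.

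The classes which we wish to control lie in a fixed tensor space $E$ of weight zero. We take $E=H^2(1)$ if $w=2$, and $E=\End(\End H^1)$ if $w=1$. Each flag $F\in\Fl$ determines a subspace $F^0E$. Put
\[
   E_0=\bigcap_{F\in\check D_M}F^0E,\qquad
   Z_e=\{F\in\check D_M: e\in F^0E\}\quad\text{for } e\in E_\CC .
\]
If $e\notin E_0$, then $\dim Z_e<m$, because $\check D_M$ is irreducible. For such an $e$, and for an endomorphism $N$ of $H^w_\CC$ with $N^{w+1}=0$, let
\begin{equation}
\label{eq:sweep}
   Z_{N,e}=\text{the Zariski closure in $\Fl$ of }\ \bigcup_{s\in\CC}\exp(sN)\,Z_e .
\end{equation}
Then $\dim Z_{N,e}\le m$. The pairs $(N,e)$ form a variety of finite type, so the components of the $Z_{N,e}$ have Pl\"ucker degree bounded by some $\delta$. We take $\delta\ge\deg\check D_M$. The same $\delta$ serves for every conjugate of the subdatum.

Our first step is to choose a starting point. Part (a) below is the known density argument of (\ref{subsec:typical}). We repeat it because we need (b) at the same point.

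\begin{proposition}
\label{prop:start}
There are $x\in V(\CC)-Y$ and $g\in G(\QQ)$ such that
\begin{itemize}
\item[(a)] $\PPP$ meets $gD_M$ transversally at $x$;
\item[(b)] if $Z\subset\Fl$ is irreducible, of dimension at most $m$ and of degree at most $\delta$, then $\PPP^{-1}(Z)$ has no component of positive dimension through $x$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose the ball $B$ disjoint from $Y$, and let $\Sigma\subset B$ be the set where (b) fails. The varieties $Z$ lie in finitely many Chow varieties. These are compact, and the dimension of the fibres of an analytic map is upper semicontinuous. Hence $\Sigma$ is closed.

We claim that $\Sigma$ contains no Hodge generic point. By (\ref{subsec:AS}), such a point would lie on a proper weakly special subvariety $V'$ of positive dimension. The monodromy group of $V'$ would be a proper connected normal subgroup of $G^{\der}$, hence trivial. The period map would then be constant on $V'$, contrary to (\ref{eq:reduction}). This proves the claim, and so we may replace $B$ by a smaller ball disjoint from $\Sigma$.

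The map $(g,v)\mapsto g^{-1}\PPP(v)$ from $G(\RR)^+\times B$ to $D$ is a surjective submersion. The inverse image $I$ of $D_M$ is thus a nonempty manifold, of real dimension $\dim G$. The projection $I\to G(\RR)^+$ has discrete fibres, by (b) applied to $g\check D_M$. By the constant rank theorem it is a local diffeomorphism on a nonempty open subset of $I$. The image of this subset contains a rational point $g$, since $G(\QQ)$ is dense in $G(\RR)$. At a point $(g,x)$ of the subset, injectivity of the differential says that no nonzero tangent vector to $B$ is mapped into the tangent space of $gD_M$. This is (a).
\end{proof}

Replace the subdatum by its conjugate under $g$. For the rest of this section we make two assumptions, which will be checked in each application:
\begin{quote}
$(*)$ the point $x$ is algebraic, and the groups $G_\CC$ and $M_\CC$, acting on the de Rham cohomology of $X_x$, are defined over $\Qbar$.
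\end{quote}
Choose a number field $k\subset\CC$ over which all these data are defined, and put $H=H^w_{\dR}(X_x/k)$. We now regard $\Fl$ as a variety of flags in $H$. The Hodge flag $F_x$, the varieties $\check D$ and $\check D_M$, and the space $E_0$ are defined over $k$.

Let $t_1,\dots,t_d$ be \'etale coordinates vanishing at $x$, and choose a basis of $\HHH$ near $x$ adapted to the Hodge filtration. Parallel transport to $x$ sends a section $b$ to $\sum_I(\nabla^Ib)(x)\,t^I/I!$. In our basis it has a matrix
\begin{equation}
\label{eq:taylor}
   P(t)=\sum_I P_I\,\frac{t^I}{I!},\qquad\text{and}\qquad \PPP(t)=P(t)F_x .
\end{equation}
Choose functions $f=(f_1,\dots,f_d)$ on a Zariski neighbourhood of $F_x$ in $\Fl$ which cut out $\check D_M$ in $\check D$. By transversality we may normalize them so that
\[
   f(\PPP(t))=t+\text{terms of higher order}.
\]

Spread everything out over $\OOO=\OOO_k[1/n]$. We enlarge $n$ whenever convenient. Thus we may assume that the varieties $V$, $\check D$, $\check D_M$ and the family are smooth over $\OOO$, that the hypotheses of (\ref{subsec:katz}) hold, and that the section $x$ does not meet the closure of $Y$. We may also assume that $E_0$ is a direct summand, and that $t$, $f$ and the chosen basis keep their properties along the whole section. All the matrices $P_I$ then have entries in $\OOO$.

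The next proposition is a form of Proposition \ref{prop:start}(b) which survives reduction modulo $p$.

\begin{proposition}
\label{prop:jets}
There is an integer $j\ge2$ such that, after $n$ is enlarged, the following holds over every field $\FF$ which is an $\OOO$-algebra. Let $N\in\End(H_\FF)$ satisfy $N^{w+1}=0$, and let $v(s)\in\FF[s]^d$ satisfy $v(0)=0$ and $v'(0)\ne0$. Suppose that the flag
\[
   F=\exp(sN)\,P(v(s))\,F_x\quad\text{over}\quad \FF[s]/(s^{j+1})
\]
lies in $\check D_M$. Then every constant vector $e\in E_\FF$ which lies in $F^0E$ belongs to $E_0\otimes\FF$.
\end{proposition}

Here $j!$ divides $n$, so that the flag is defined.

\begin{proof}
For each $j$, the counterexamples $(N,v,e)$ are given by a finite system of polynomial equations over $k$. To express the conditions $v'(0)\neq0$ and $e\notin E_0$ by equations, we add as unknowns a linear form taking the value $1$ on $v'(0)$, and a linear form on $E/E_0$ taking the value $1$ on $e$. The system for $j+1$ contains that for $j$.

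Suppose that every one of these systems has a complex solution. Then together they generate a proper ideal in a polynomial ring over $\CC$ in countably many variables. Since $\CC$ is uncountable, this ideal has a complex zero. We obtain $N$, a vector $e\notin E_0$, and a nonconstant formal curve $v(s)$ such that $\exp(sN)\PPP(v(s))$ lies in $Z_e$. So $\PPP(v(s))$ lies in a component $Z$ of the variety (\ref{eq:sweep}). An analytic set which contains a nonconstant formal curve through $x$ has positive dimension at $x$. This contradicts Proposition \ref{prop:start}(b).

Hence for some $j$ the equations generate the unit ideal over $k$. They do so over $\OOO$ once $n$ is enlarged.
\end{proof}

Now let $\fp$ be a prime of $\OOO$ with completion $\ZZ_p$, where $p\ge j+2$. We call such a prime \emph{admissible}. Put
\[
   R=W[\pi],\qquad \pi^{p-1}=-p,\qquad\text{so that}\qquad R/pR=\Fbar[\pi]/(\pi^{p-1}).
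\]
Let $L$ be the fraction field of $R$. For $\tau\in R^d$ there is a unique point $y\in V(R)$ congruent to $x$ with coordinates $t=\pi\tau$. The ideal $\pi R$ has divided powers, and $P(\pi\tau)$ is the crystalline identification
\[
   H^w_{\dR}(X_y/R)\cong H^w_{\cris}(X_0/W)\otimes_W R\cong H_R,
\]
where $X_0$ is the common reduction of $X_x$ and $X_y$ over $\Fbar$. It carries the Hodge flag of $X_y$ to $F_y=P(\pi\tau)F_x$, and the unramified tensors to those defined over $L_0$.

Write $\Psi_i\in\End(H_{\FF_p})$ for the values of the $p$-curvature operators at the reduction of $x$. Write $R\langle\tau\rangle$ for the ring of power series whose coefficients tend to zero. The following congruence is the heart of the construction.

\begin{proposition}
\label{prop:congruence}
The matrix $P(\pi\tau)$ has entries in $R\langle\tau\rangle$, and
\begin{equation}
\label{eq:congruence}
   P(\pi\tau)\equiv\exp\Big(\pi\sum_i\tau_i^p\Psi_i\Big)\sum_{|I|<p-1}P_I\frac{(\pi\tau)^I}{I!}\pmod p .
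\end{equation}
\end{proposition}

\begin{proof}
For $a>0$, the $\pi$-adic valuation of $\pi^a/a!$ is the sum of the digits of $a$ in base $p$, so $\pi^a/a!\in\pi R$. By (\ref{subsec:katz}), the operator $\nabla_i^{p(w+1)}$ is divisible by $p$. Hence $P_I\to0$, which gives the first assertion.

Write $I=I_0+pJ$, where the entries of $I_0$ are less than $p$. Then $P_I\equiv\Psi^JP_{I_0}$ modulo $p$, and this vanishes if $|J|>w$. For $a,b<p$, the quotient of $(a+pb)!$ by $a!\,b!\,(p!)^b$ is congruent to $1$ modulo $p$. By Wilson's theorem,
\[
   \frac{(\pi\tau_i)^p}{p!}=-\frac{\pi\tau_i^p}{(p-1)!}\equiv\pi\tau_i^p\pmod p .
\]
So for $|J|\le w$ the term of index $I$ in (\ref{eq:taylor}) is congruent to
\[
   \Big(\prod_i\frac{(\pi\tau_i^p\Psi_i)^{J_i}}{J_i!}\Big)\,P_{I_0}\frac{(\pi\tau)^{I_0}}{I_0!}.
\]
Now sum over $J$ and $I_0$. The terms with $|I_0|\ge p-1$ vanish modulo $p$.
\end{proof}

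Look at (\ref{eq:congruence}) modulo $\pi^2$. It says that $P(\pi\tau)F_x$ differs from $F_x$ by $\pi$ times the tangent vector
\[
   d\PPP(\tau)+\sum_i\tau_i^p\,\Psi_i\cdot F_x .
\]
The equations of $\check D$ vanish on the power series $\PPP(t)$, so each $\Psi_i\cdot F_x$ is tangent to $\check D$. Define a linear map $\Phi_\fp$ of $\FF_p^d$ by
\begin{equation}
\label{eq:Phi}
   \Phi_\fp(\tau)=df\Big(\sum_i\tau_i\,\Psi_i\cdot F_x\Big).
\end{equation}
Thus $\Phi_\fp$ is the component of the $p$-curvature normal to $\check D_M$, where the normal space is identified with the tangent space of $V$ by means of $d\PPP$.

\begin{proposition}
\label{prop:main}
Let $\fp$ be an admissible prime for which $\Phi_\fp$ is not nilpotent. Then there is a point $y\in V(R)$, congruent to $x$ and not in $Y$, such that
\begin{itemize}
\item[(a)] $F_y\in\check D_M$, and the $p$-adic period map is transversal to $\check D_M$ at $y$;
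\item[(b)] every $e\in E\otimes L_0$ which lies in $F_y^0E$ belongs to $E_0\otimes L_0$.
\end{itemize}
\end{proposition}

\begin{proof}
The series $\Theta(\tau)=\pi^{-1}f(P(\pi\tau)F_x)$ lies in $R\langle\tau\rangle^d$, and
\begin{equation}
\label{eq:artinschreier}
   \Theta(\tau)\equiv\tau+\Phi_\fp(\tau_1^p,\dots,\tau_d^p)\pmod\pi .
\end{equation}
A Frobenius-linear endomorphism of $\Fbar^{\,d}$ which is not nilpotent has a nonzero fixed vector. So the right-hand side has a zero $\bar\tau\ne0$. Its Jacobian matrix is the identity. By Hensel's lemma, $\bar\tau$ lifts to a zero $\tau\in R^d$ of $\Theta$, at which the Jacobian is invertible. The corresponding point $y$ satisfies (a). It is not in $Y$, since its reduction is not in the closure of $Y$.

Suppose that $e$ violates (b). By (a), we have $E_0\subset F_y^0E$. So we may subtract from $e$ an element of $E_0\otimes L_0$, and multiply by a power of $p$, in such a way that $e\in E\otimes W$ and its reduction $\bar e$ is not in $E_0\otimes\Fbar$.

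Now apply the homomorphism
\[
   R\map\Fbar[s]/(s^{j+1}),\qquad \pi\longmapsto s,
\]
which exists because $p-1\ge j+1$. The vector $e$ goes to the \emph{constant} vector $\bar e$, since its coordinates lie in $W$. The point $\pi\tau$ goes to a jet $v(s)$ with $v(0)=0$ and $v'(0)=\bar\tau\ne0$. Each $\tau_i^p$ goes to the constant $\bar\tau_i^p$. By (\ref{eq:congruence}), the flag $F_y$ goes to
\[
   \exp(sN)\,P(v(s))\,F_x,\qquad\text{where}\quad N=\sum_i\bar\tau_i^p\,\Psi_i .
\]
We have $N^{w+1}=0$ by (\ref{subsec:katz}). This contradicts Proposition \ref{prop:jets}.
\end{proof}

It remains to find primes at which $\Phi_\fp$ is not nilpotent. This is much less than ordinary reduction, and it will follow from a statement about traces.

\begin{proposition}
\label{prop:primes}
Let $U$ be an $\ell$-adic representation of the Galois group of $k$, of dimension $b$, unramified at almost all primes. Suppose that the action on some stable lattice is trivial modulo a power $\ell^a>2b$, and that $U$ is Hodge--Tate at some place over $\ell$, with a nonzero weight. Suppose that almost all the Frobenius traces $a_\fp$ are rational, with $|a_\fp|\le b$. Then $a_\fp\notin\ZZ$ for infinitely many primes $\fp$ of degree one.
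\end{proposition}

\begin{proof}
We have $a_\fp\equiv b$ modulo $\ell^a$. So if $a_\fp$ is an integer, it equals $b$. Suppose that this happens for almost all primes of degree one. These have density one, so by Chebotarev's theorem the character of $U$ is constant. Then the semisimplification of $U$ is trivial, and all its Hodge--Tate weights vanish, a contradiction.
\end{proof}

The condition on the lattice can always be met by enlarging $k$, and we shall assume that this has been done. Having chosen $\fp$, we also fix a $k$-isomorphism of an algebraic closure $\bar L$ with $\CC$. In this way $y$ becomes a complex point of $V$.

\section{Proof of the first theorem}
\label{section:picard}

Here $w=2$ and $G=SO(\Lambda_0^\perp)$, which is $\QQ$-simple. Let $(h,q,h)$ be the Hodge numbers of $\Lambda_0^\perp$. By Griffiths transversality the period dimension is at most $hq$, so $r\le q$. Choose a rational subspace $\Lambda\subset\Lambda_0^\perp$ of dimension $r$ which is of type $(1,1)$ at some point of $D$. Let $D_M$ be a component of
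\[
   \{F\in D:\Lambda\subset F^1\},
\]
and let $M$ be its generic Mumford--Tate group. This is $SO((\Lambda_0\oplus\Lambda)^\perp)$. The codimension of $D_M$ is $d=rh$, and its normal space at $F$ is $\Hom(\Lambda,H/F^1)$.

Let $Y$ be the Zariski closure of the set of algebraic points of Picard number $\rho+r$. Suppose that $Y\ne V$. We make the reduction (\ref{eq:reduction}), take $x$ from Proposition \ref{prop:start}, and replace $\Lambda$ by $g\Lambda$. By the Lefschetz theorem, $\Lambda_0\oplus\Lambda$ consists of divisor classes on $X_x$.

We shall twice use the following remark. \emph{If $v\in V(\CC)$ is an isolated point of the locus on which some given divisor classes of $X_v$ remain of type $(1,1)$, then $v$ is algebraic.} For otherwise the $\Qbar$-Zariski closure of $v$ has positive dimension, and the line bundles in question spread out over a neighbourhood of $v$ in it.

Thus $x$ is algebraic. The groups $G$ and $M$ are defined by cup products and Chern classes, so $(*)$ holds. If $r=q$, then $X_x$ already has Picard number $\rho+r$, which is impossible since $x\notin Y$. So $r<q$. The isotropic $h$-planes in $(\Lambda_0\oplus\Lambda)^\perp_\CC$ then form a single $M(\CC)$-orbit, and they span that space. Since $F^1=(F^2)^\perp$, we find
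\begin{equation}
\label{eq:E0}
   E_0=(\Lambda_0\oplus\Lambda)\otimes k .
\end{equation}

\begin{proposition}
\label{prop:hassewitt}
There are infinitely many admissible primes at which $\Phi_\fp$ is not nilpotent.
\end{proposition}

\begin{proof}
Let $\varphi$ be the crystalline Frobenius on $H_{\ZZ_p}$. Modulo $p$ it kills $F^1$ and maps $H/F^1$ isomorphically onto $C_0$. Let $\bar\varphi$ be the induced endomorphism of $H/F^1$, the Hasse--Witt operator.

Let $\lambda$ be the Chern class of a line bundle on the reduction of $X_x$ over $\FF_p$. It is represented by logarithmic differentials, and these are fixed by the Cartier operator. So $\lambda$ lies in $C_1\cap F^1$, and its classes in $C_1/C_0$ and $F^1/F^2$ correspond. Katz's formula (\ref{subsec:katz}) gives, for $\tau\in\FF_p^d$,
\[
   \sum_i\tau_i\Psi_i\,\lambda=\pm\,\varphi\big(\kappa(\tau)\lambda\big).
\]
The identification of the tangent space of $V$ with the normal space $\Hom(\Lambda,H/F^1)$ is $\tau\mapsto\kappa(\tau)|\Lambda$. Comparing with (\ref{eq:Phi}), we see that $\Phi_\fp$ is the direct sum of $r$ copies of $\pm\bar\varphi$.

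Apply Proposition \ref{prop:primes} to $U=H^2(X_{x,\Qbar},\QQ_\ell(1))$. By the Weil conjectures, $pa_\fp$ is an integer at a prime of degree one, and $|a_\fp|\le\dim U$. There is a nonzero Hodge--Tate weight because $h>0$ \cite{Faltings}. So $pa_\fp$ is prime to $p$ for infinitely many admissible primes. By \cite{KM} we have $pa_\fp=\tr\varphi$, and this is congruent to $\tr\bar\varphi$. Hence $\bar\varphi$ is not nilpotent at these primes.
\end{proof}

Choose such a prime, and let $y$ be the point given by Proposition \ref{prop:main}. We compute the Picard number of $X_y$ over $\bar L$.

The classes in $\Lambda_0\oplus\Lambda$ are rational multiples of Chern classes of line bundles on $X_0$. They lie in $F^1_y$, by part (a). By (C1), suitable powers of these bundles extend to $X_y$. So the Picard number is at least $\rho+r$.

Conversely, a line bundle on $X_y\otimes\bar L$ is defined over a finite extension of $L$, and it extends to the smooth model over the ring of integers. By (C1) its Chern class is unramified, and it lies in $F_y^1$. By part (b) and (\ref{eq:E0}), it lies in $(\Lambda_0\oplus\Lambda)\otimes L_0$. In characteristic zero the Picard number is the dimension of the space spanned by the de Rham Chern classes. So it is exactly $\rho+r$.

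Finally, the transversality in part (a) says that no nonzero tangent vector at $y$ has a Kodaira--Spencer map which kills all the divisor classes of $X_y$. This is an algebraic condition, and it continues to hold when $y$ is regarded as a complex point. By the remark above, $y$ is algebraic. Thus $y\in Y$, contrary to Proposition \ref{prop:main}. This proves Theorem \ref{theorem:picard}. \qed

\section{Proof of the second theorem}
\label{section:abelian}

Here $w=1$. Replace $V$ by its smooth locus. Its monodromy group is a nontrivial connected normal subgroup of $G^{\der}$, hence equal to $G^{\der}$. Let $Y$ be the Zariski closure of the set of points described in the theorem, and suppose that $Y\neq V$. We may make the reduction (\ref{eq:reduction}), since transversality for a subvariety of $V$ implies transversality for $V$.

Take $x$ from Proposition \ref{prop:start}, and conjugate the subdatum accordingly. Let $S\to T$ be the connected Shimura variety with domain $D_M$, at a small enough level. This morphism is defined over $\Qbar$, and $x$ lifts to an isolated point of $V\times_TS$. So $x$ is algebraic. We use the same letter for the corresponding point of $S$.

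The groups $G$ and $M$ are the stabilizers of finitely many Hodge tensors of weight zero on $A_x$. So $(*)$ holds by (C2). The tensors which define $G$ extend to horizontal sections over $T$, and those which define $M$ extend to horizontal sections over $S$. We take $k$ so large that $S$, $T$ and these sections are defined over it, and that (C3) applies to $A_x$. We include them among the data spread out over $\OOO$.

\begin{proposition}
\label{prop:normal}
There are infinitely many admissible primes at which $\Phi_\fp$ is not nilpotent.
\end{proposition}

\begin{proof}
Let $\fm\subset\fg\subset\End(H)$ be the Lie algebras of $M$ and $G$, and let $\fn=\fg/\fm$. The normal space to $\check D_M$ at $F_x$ is $\fn/F^0\fn$. For large $p$ the same holds modulo $p$, with the lattices induced from $\End(H_{\ZZ_p})$.

Let $\varphi$ be the crystalline Frobenius on $H_{\ZZ_p}$, and let $\varphi'=p\varphi^{-1}$ be the Verschiebung. By (C2), $\varphi$ fixes the tensors which define $G$ and $M$. So the operator
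\[
   \Xi(\xi)=\varphi\,\xi\,\varphi'=p\,\varphi\,\xi\,\varphi^{-1}
\]
preserves the lattices $\fg$ and $\fm$. Modulo $p$, the image of $\varphi'$ and the kernel of $\varphi$ are both $F^1$. Hence $\Xi$ kills $F^0\fg$ modulo $p$.

The Cartier isomorphisms $H/C_0\to F^1$ and $H/F^1\to C_0$ are induced by $\varphi'$ and $\varphi$. Katz's formula therefore reads
\[
   \sum_i\tau_i\Psi_i=\pm\,\varphi\,\kappa(\tau)\,\varphi'\qquad\text{for }\tau\in\FF_p^d,
\]
where $\kappa(\tau)\in\fg/F^0\fg\subset\Hom(F^1,H/F^1)$. Thus $\pm\Phi_\fp$ is the map induced by $\Xi$ on $\fn/F^0\fn$, and
\begin{equation}
\label{eq:trace}
   \pm\tr\Phi_\fp\equiv\tr(\Xi\,|\,\fn)=p\,\tr(\varphi\,|\,\fn)\pmod p .
\end{equation}

The Betti form of $\fn$ is a rational representation of the Mumford--Tate group of $A_x$. Let $U$ be its $\ell$-adic realization. By (C3), the traces $a_\fp$ are rational, and $a_\fp=\tr(\varphi\,|\,\fn)$ at admissible primes. The eigenvalues are quotients $\alpha/\beta$ of Frobenius eigenvalues on $H^1$. They have absolute value one, and $p\alpha/\beta=\alpha\bar\beta$ is an algebraic integer. So $|a_\fp|\le\dim U$ and $pa_\fp\in\ZZ$. By (C2), the Hodge--Tate weights of $U$ are given by the Hodge filtration of $\fn$. One of them is nonzero, since $\dim\fn/F^0\fn=d>0$. Proposition \ref{prop:primes} and (\ref{eq:trace}) now show that $\tr\Phi_\fp\ne0$ for infinitely many admissible primes.
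\end{proof}

Choose such a prime, and let $y$ be given by Proposition \ref{prop:main}. We first show that it lies on a Hecke translate of $S$.

\begin{proposition}
\label{prop:hecke}
There is $\gamma\in G(\QQ)$ such that $V$ meets the image of $\gamma D_M$ transversally at the complex point $y$. The crystalline identification of $H^1_{\dR}(A_y)$ with $H_{\bar L}$ carries the compact dual of $\gamma D_M$ to $\check D_M$.
\end{proposition}

\begin{proof}
We claim that there is a point $z\in S(R)$, congruent to $x$, with $F_z=F_y$. The period map of $S$ is a local isomorphism onto $\check D_M$. Choose \'etale coordinates $u$ on $S$ at $x$, and functions $f'$ giving \'etale coordinates on $\check D_M$ at $F_x$, which correspond to first order. These choices are made over $\OOO$, before $\fp$ is chosen. Proposition \ref{prop:congruence} applies equally to the family over $S$. Put $u=\pi\sigma$. As in (\ref{eq:artinschreier}), the equation $\pi^{-1}f'(F_z)=\pi^{-1}f'(F_y)$ reduces modulo $\pi$ to one of the form
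\[
   \sigma+\Phi'(\sigma_1^p,\dots,\sigma_m^p)=c,
\]
with $\Phi'$ linear. The left-hand side is an \'etale endomorphism of the additive group of dimension $m$, so it is surjective on $\Fbar$-points. Hensel's lemma gives $z$.

The abelian schemes $A_y$ and $A_z$ have the same reduction $A_0$. The Chern class of the Poincar\'e bundle on $A_0\times A_0^\vee$ is the identity map of $H^1_{\cris}(A_0)$. It lies in $F^1$ for the lifting $A_z\times A_y^\vee$, because $F_z=F_y$. By (C1), a power of the Poincar\'e bundle lifts. So multiplication by some $p^a$ on $A_0$ lifts to an isogeny $A_z\to A_y$. Dividing by $p^a$, we obtain a quasi-isogeny which induces the crystalline identification on de Rham cohomology.

That identification is parallel transport, so it preserves the horizontal tensors which define $G$. Now pass to $\CC$. The quasi-isogeny gives an isomorphism of rational Hodge structures which preserves these tensors. If we lift $y$ to $D$ and $z$ to $D_M$, it becomes an element $\gamma\in G(\QQ)$ taking the lift of $z$ to the lift of $y$.

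The tensors which define $M$ are horizontal over $S$. So the tensors on $A_y$ which define $\gamma M\gamma^{-1}$ correspond, under the crystalline identification, to those on $A_x$ which define $M$. This gives the last assertion. Transversality is an algebraic condition on these tensors and on the Kodaira--Spencer map at $y$, and it holds by Proposition \ref{prop:main}(a).
\end{proof}

It follows, as for $x$, that $y$ is algebraic. Put $M'=\gamma M\gamma^{-1}$, and let $M_y\subset M'$ be the Mumford--Tate group of $A_y$. It remains to show that these groups are equal.

The Lie algebra of $M_y$ is a rational sub-Hodge structure of $\End H^1(A_y,\QQ)$. Choose a projector $e$ onto it which is a morphism of Hodge structures. Then $e$ is a Hodge tensor in $E$. By (C2) its de Rham component is unramified, so by Proposition \ref{prop:main}(b) it lies in $E_0\otimes L_0$. By Proposition \ref{prop:hecke}, this means that $e\in F^0E$ for every $F\in\gamma D_M$. Since $e$ is rational and of weight zero, it is a Hodge tensor at every point of $\gamma D_M$. Hence $M'$ fixes $e$, and so $M_y$ is normal in $M'$.

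But the points of $\gamma D_M$ are the conjugates under $M'(\RR)^+$ of the Hodge structure at $y$. So they all factor through $M_y$, and therefore $M_y=M'$. Thus $y\in Y$, contrary to Proposition \ref{prop:main}. This proves Theorem \ref{theorem:abelian}. \qed

\section{Examples}
\label{section:examples}

We now derive the corollaries. In each case it suffices to know the monodromy and to count dimensions.

\noindent
{\bf Quintic surfaces.} The primitive cohomology of a smooth quintic in $\PP^3$ has Hodge numbers $(4,44,4)$, and $\rho=1$. The monodromy group is the full special orthogonal group \cite{Beauville}. The period dimension is $56-16=40$, by the infinitesimal Torelli theorem \cite{Griffiths}. Theorem \ref{theorem:picard} with $r=10$ gives Corollary \ref{cor:quintic}. The Zilber--Pink conjecture predicts that $11$ is the largest number with this property.

\noindent
{\bf K3 surfaces.} In Corollary \ref{cor:K3} we have $\dim\Lambda_0^\perp=22-\rho\ge5$. By Zarhin's theorem \cite{Zarhin}, the generic Mumford--Tate group is $SO(\Lambda_0^\perp)$. The monodromy group is a nontrivial connected normal subgroup, so it is the whole group. Now apply Theorem \ref{theorem:picard} with $r=h^{2,0}=1$.

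\noindent
{\bf The typical locus.} The condition in Corollary \ref{cor:criterion} is necessary by the definition in (\ref{subsec:typical}). Conversely, let $y$ be as in Theorem \ref{theorem:abelian}. The component through $y$ of the intersection of $V$ with the image of $\gamma D_M$ has codimension $d$ and generic Mumford--Tate group $\gamma M\gamma^{-1}$. So it is typical. In $\AAA_g$, the special subvariety $\AAA_1\times\AAA_{g-1}$ has codimension $g-1$, and this gives the second assertion. Subvarieties of dimension at least $g$ were treated in \cite{KU}.

\noindent
{\bf Real multiplication.} Let $K$ be a totally real field of degree $g$. The form
\[
   \big((a,b),(a',b')\big)\longmapsto\tr_{K/\QQ}(ab'-a'b)
\]
makes $K^2$ a rational symplectic space of dimension $2g$. Let $M$ be the group of $K$-linear automorphisms whose determinant over $K$ is rational. It is the generic Mumford--Tate group on a product of $g$ upper half planes, and its commutant is $K$. So an abelian variety whose Mumford--Tate group is a rational conjugate of $M$ has endomorphism algebra isomorphic to $K$.

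The Jacobians of smooth curves of genus six form a Hodge generic subvariety of $\AAA_6$ of dimension $15$, and $15+6=\dim\AAA_6$. The intermediate Jacobians of smooth cubic threefolds form a Hodge generic subvariety of $\AAA_5$ of dimension $10$, by \cite{CG} and \cite{Beauville}, and $10+5=\dim\AAA_5$. After adding a level structure, Theorem \ref{theorem:abelian} gives Corollary \ref{cor:RM}.

\section{Problems}

We close with the questions which our method leaves open.

\begin{itemize}
\renewcommand{\labelitemi}{$\circ$}
\parskip5pt

\item {\it Prove density in the classical topology.} The point $y$ is close to $x$ at one $p$-adic place, and we have no information about the position of its complex conjugates.

\item {\it Determine the Mumford--Tate group in Theorem \ref{theorem:picard}.} The arguments of Section \ref{section:construction} apply to any fixed tensor space $E$. What is missing is the analogue of (C2) for Hodge tensors on an arbitrary variety.

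\item {\it Treat cycles of higher codimension.} Here one would need a substitute for the lifting statement in (C1), that is, a case of the $p$-adic variational Hodge conjecture.

\item {\it Make the construction effective.} The integer $j$ in Proposition \ref{prop:jets} comes from a compactness argument. A bound for it, and for the excluded primes, would tell us how large $p$ must be for a given starting point $x$.

\end{itemize}

\end{document}
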